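\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newenvironment{proof}{\trivlist\item[]\emph{Proof}:}%
{\unskip\nobreak\hskip 1em plus 1fil\nobreak$\Box$\parfillskip=0pt\endtrivlist}

\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\tf}{\mathit{tf}}
\newcommand{\idf}{\mathit{idf}}
\newcommand{\row}{\mathrm{row}}
\newcommand{\col}{\mathrm{col}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Multi-Pattern Top-$k$ Document Retrieval in Polylogarithmic Time\\
and $n^r/2^{\widetilde\Omega(\sqrt{\log n})}$ Space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A bag-of-words query on a collection of strings of total length $n$ gives $r$
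patterns and asks for the $k$ documents with the largest total relevance, for
example under the $\tf\times\idf$ model. One pattern can be handled in optimal
time and linear space. With two patterns, polylogarithmic time per document has
required $n^2/\polylog(n)$ space, and this was conjectured to be necessary. For
every constant $r\ge 2$ we answer these queries exactly, in polylogarithmic time
per document, within $n^r/2^{\Omega(\sqrt{\log n/\log\log n})}$ space.

The result rests on a new trade-off for set intersection. For sets of total size
$N$, the classical solution with query time $T$ takes $O(N^2/T^2)$ space. Ours
takes $N^2/2^{\Omega(T^{1/3})}$ space as long as
$T\le(\log N/\log\log N)^{3/2}$. For $T=N^\eta$ with $\eta$ small it takes
$N^{2-\Omega(\sqrt\eta/\log(1/\eta))}$ space. For $m$ subsets of any
polylogarithmic universe we obtain $O(\log^2 m)$ time and
$m^{2-\Omega(1/(\log\log m)^2)}$ space.

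Our main tool is an identity that halves the dimension in a table of inner
products. It costs a query $O(\tau^2)$ accesses to an auxiliary table that is
$2^\tau$ times smaller than the original one.
\end{abstract}

\section{Introduction}

A search engine receives a few terms and returns the documents that score best
on all of them together. When the terms are arbitrary strings, rather than words
from a fixed vocabulary, only the case of a single term is well understood.
Muthukrishnan~\cite{Mut02} listed the documents that contain a pattern in time
linear in the sizes of the pattern and of the output. Hon, Shah and
Vitter~\cite{HSV09} ranked those documents within linear space. Navarro and
Nekrich~\cite{NN13} then reported the top $k$ documents for a pattern of length
$p$ in $O(p/\log_\sigma n+k)$ time, where $n$ is the length of the collection and
$\sigma$ is the alphabet size. They singled out {\em bag-of-words} queries, which
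combine the relevances of several patterns, as the main long-term question, and
doubted that good worst-case bounds exist for it.

Two patterns already show the difficulty. Ferragina et al.~\cite{FKMS03} list
the $t$ documents that contain both in $O(p+n^\alpha+t)$ time, using
$n^{2-\alpha}\,\polylog(n)$ space. Cohen and Porat~\cite{CP10}, Hon et
al.~\cite{HSTV10} and Biswas et al.~\cite{BGST18} reached linear space with a
query time of about $\sqrt{nt}$, and the last two papers also rank the answers.
None of these techniques gives polylogarithmic time below $n^2/\polylog(n)$
space, which is essentially the cost of tabulating an answer for every pair of
suffix tree nodes.

The obstacle is the {\em set intersection} problem: store sets of total size $N$
so as to tell whether two of them meet, or in how many elements. Tabulating the
pairs of sets with more than $T$ elements, and scanning the other sets, gives
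time $O(T)$ and space $O(N+N^2/T^2)$~\cite{CP10,GKLP17}. P\v{a}tra\c{s}cu and
Roditty~\cite{PR14} conjectured that constant time requires nearly quadratic
space, even in a polylogarithmic universe. The Strong Set Disjointness Conjecture
of Goldstein et al.~\cite{GKLP17} states that $N^2/T^2$ is optimal for every $T$,
up to polylogarithmic factors. It underlies many conditional lower bounds.
Afshani and Nielsen~\cite{AN16} proved such a bound in the semigroup model: for
both set intersection and two-pattern counting, space $S$ and time $T$ must
satisfy $ST^2=\Omega(n^2/\log^4 n)$.

Recently, Alman and Vassilevska Williams~\cite{AV26} showed that subtraction
helps. For every $\eps<0.1204$ and $\beta>0$ there is a $\gamma>0$ such that $m$
vectors of dimension $\Delta\le m^\eps$ can be preprocessed in
$O(m^2/\Delta^\gamma)$ time, after which any inner product takes
$O(\Delta^\beta)$ time. Majdoddin~\cite{Maj26} extended this to $\eps<0.172$, and
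Karingula and Lovett~\cite{KL26} simplified the underlying argument. In these
bounds the saving and the query time are both fixed powers of the dimension. As
stated, they save only a polylogarithmic factor when the query time is
polylogarithmic.

\paragraph{Our Results.}
We show that the saving can be exponential in a power of the query time. We work
in the RAM model with words of logarithmic length, and measure space in words.
All queries are deterministic and all bounds are worst-case. Logarithms are in
base 2. Our bounds involve the function
\[
\lambda(n,T)=\frac{\sqrt{\log n\cdot\log T}}{\log(2+\log n/\log T)}.
\]

Let $w(P,d)$ be the {\em weight} of pattern $P$ in document $d$. As
in~\cite{NN13}, it may be any function of $d$ and of the starting positions of
$P$ in $d$, such as the term frequency $\tf(P,d)$. We take it to be zero if $P$
does not occur in $d$. Let $\mu(P)$ be a {\em multiplier} that depends only on
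the starting positions of $P$ in the whole collection, such as the inverse
document frequency $\idf(P)$ written with $O(\log n)$ bits. Both are integers in
$[0,n^{O(1)}]$. The {\em score} of $d$ for patterns $P_1,\ldots,P_r$ is
$\sum_j\mu(P_j)\,w(P_j,d)$. A {\em conjunctive} query ranks the documents that
contain all the patterns, and a {\em disjunctive} one ranks those that contain at
least one.

\begin{theorem}\label{thm:topk}
Let $\cD$ be a collection of documents of total length $n$ over the alphabet
$[1,\sigma]$, let $r\ge2$ be a constant, and let $\log^2n\le T\le n$. There is a
data structure of $O(n^r/2^{\Omega(\lambda(n,T))})$ words that, given $r$ packed
patterns of total length $p$ and $k\ge1$, reports the $k$ documents of highest
score, in order, in $O(p/\log_\sigma n+kT\log^4n)$ time. Queries may be
conjunctive or disjunctive, and $k$ need not be known in advance.
\end{theorem}

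With $T=\log^2n$ we obtain $O(p/\log_\sigma n+k\log^6n)$ time and
$n^r/2^{\Omega(\sqrt{\log n/\log\log n})}$ space. The heart of the theorem is a
new trade-off for set intersection, which is of independent interest.

\begin{theorem}\label{thm:sets}
Let $2\le T\le N$ and $\kappa(N,T)=\min\{T^{1/3},\lambda(N,T)\}$. A family of
nonempty sets of total size $N$ can be stored in $O(N^2/2^{c\,\kappa(N,T)})$
words, so that the size of the intersection of any two of them is computed in
$O(T)$ time. Here $c>0$ is an absolute constant.
\end{theorem}

The following table compares this with the classical trade-off, omitting
polylogarithmic factors from the latter. In the last row $\eta>0$ is small.

\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{l|l|l}
Query time & Classical space & Theorem~\ref{thm:sets}\\ \hline
$T\le(\log N/\log\log N)^{3/2}$ & $N^2$ & $N^2/2^{\Omega(T^{1/3})}$\\
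$\log^{3/2}N$ & $N^2$ & $N^2/2^{\Omega(\sqrt{\log N/\log\log N})}$\\
$N^\eta$ & $N^{2-2\eta}$ & $N^{2-\Omega(\sqrt\eta/\log(1/\eta))}$
\end{tabular}
\end{center}

Thus the Strong Set Disjointness Conjecture fails for every $T$ from
$\omega((\log\log N)^3)$ up to a small power of $N$. On small universes the
saving is almost polynomial.

\begin{theorem}\label{thm:universe}
There is a constant $c'>0$ such that, whenever
$2\le\Delta\le2^{c'\sqrt{\log m/\log\log m}}$, any $m$ subsets of a universe of
size $\Delta$ can be stored in $O(m^{2-\Omega(1/(\log\Delta\,\log\log m))})$
words, so that intersection sizes are computed in $O(\log^2m)$ time.
\end{theorem}

For $\Delta=\log^am$ the space is $m^{2-\Omega(1/(\log\log m)^2)}$, and the query
time does not depend on the constant $a$.

These results have limits. With polylogarithmic time our space is still
$N^{2-o(1)}$, so we do not reach $N^{2-\eps}$. We improve nothing for constant
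time or for linear space. The constants are far too large for practical use.

We owe the general plan to Alman and Vassilevska Williams~\cite{AV26}: store the
products that many answers share, and compute the remaining ones at query time.
They build on an identity of Sch\"onhage~\cite{Sch81}, in which the cross terms
of a sum over a grid of products collapse. We replace it with an identity in
which every stored product serves exponentially many grids. The grids come from a
combinatorial design~\cite{NW94}, and we separate them with characters, in the
manner of matching vector codes~\cite{Yek08,Efr12,DGY11}. We do not use the
theorems of~\cite{AV26} or fast matrix multiplication.

Section~\ref{sec:frame} reduces top-$k$ queries to finding the heaviest common
element of two small sets, and states our result on inner products.
Section~\ref{sec:halve} proves the identity, and Section~\ref{sec:ip} applies it
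recursively. Section~\ref{sec:sets} derives the results on sets and completes the
proof of Theorem~\ref{thm:topk}. Section~\ref{sec:concl} lists open problems.

\section{Multi-Pattern Top-$k$ Framework}
\label{sec:frame}

We write $[m]=\{0,\ldots,m-1\}$. An interval is {\em dyadic} if it has the form
$[i2^j,(i+1)2^j)$. A {\em dictionary} stores keys of $O(1)$ words, with their
values, in linear space and with constant worst-case search time~\cite{FKS84}.
Whenever objects are indexed by a sparse set of tuples, we locate them with a
dictionary. Throughout, $n$, $m$ and $N$ are larger than a suitable constant.

Let $\cT$ be the generalized suffix tree of $\cD$, with a distinct terminator for
each document. The {\em locus} of $P$ is the highest node whose string starts
with $P$, and the leaves below it are the occurrences of $P$. With $O(n)$ words,
one finds the locus, or learns that $P$ does not occur, in
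$O(1+|P|/\log_\sigma n)$ time~\cite[Sec.~2]{NN13}. Patterns with the same locus
$v$ have the same occurrences. We therefore write $w(v,d)$ and $\mu(v)$, and say
that $d$ {\em contains} $v$ if it contains those patterns.

The paths in the following proof are the pointers of Hon et al.~\cite{HSV09}.

\begin{lemma}\label{lem:canon}
There are $O(n)$ weighted sets of documents $C_J$, of total size $O(n\log^2n)$,
and for every locus $v$ a list $\cJ(v)$ of $O(\log n)$ indices, with the
following property. The sets $C_J$ with $J\in\cJ(v)$ partition the documents that
contain $v$, and each such document $d$ has weight $w(v,d)$ in its set.
\end{lemma}
\begin{proof}
Fix $d$, and group the nodes of $\cT$ by the set of leaves of $d$ below them,
ignoring the nodes that have none. Each group is a vertical path. The leaf sets
are nested or disjoint, so there are $O(|d|)$ groups. All the loci on a path give
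$d$ the same weight, which we attach to the path.

Number the nodes so that every path of the heavy path decomposition of
$\cT$~\cite{ST83} is an interval. A vertical path meets $O(\log n)$ heavy paths,
so it is a disjoint union of $O(\log^2n)$ dyadic intervals. For each of those
intervals $J$, put $d$ in $C_J$ with the weight of the path. Let $\cJ(v)$ consist
of the dyadic intervals that contain $v$. If $d$ contains $v$, then $v$ lies in
exactly one interval of exactly one path of $d$. Otherwise it lies in none.
\end{proof}

\paragraph{Common elements of small sets.}
A {\em best common element} of two weighted sets is an element of their
intersection that maximizes the sum of its two weights. In Section~\ref{sec:sets}
we prove the next lemma.

\begin{lemma}\label{lem:best}
There is a constant $c_1>0$ for which the following holds. Let
$\log^2n\le T\le n$ and $s=\lceil2^{c_1\lambda(n,T)}\rceil$. Consider nonempty
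sets of at most $s$ elements each, of total size $O(ns\log^2n)$, with integer
weights in $[0,n^{O(1)}]$. They can be stored in $O(n^2\log^8n/s)$ words so that,
in $O(T\log^2n)$ time, we find a best common element of any two of them and its
two weights, or report that they are disjoint.
\end{lemma}

Since $T\ge\log^2n$, we have $\lambda(n,T)=\Omega(\sqrt{\log n/\log\log n})$.
Hence the space in the lemma is $n^2/2^{\Omega(\lambda(n,T))}$. We now derive
Theorem~\ref{thm:topk} from it.

\paragraph{Two patterns.}
We solve a slightly more general conjunctive problem. A subset
$\cD'\subseteq\cD$ and integer offsets $o(d)\in[0,n^{O(1)}]$ are fixed in
advance. Given loci $v$ and $v'$, we must list the documents of $\cD'$ that
contain both, by decreasing value of
\begin{equation}\label{eq:score}
\mu(v)\,w(v,d)+\mu(v')\,w(v',d)+o(d).
\end{equation}
Delete the documents outside $\cD'$ from all the sets $C_J$. A {\em cell} is a
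set $C_J\cap C_{J'}\cap E$, where $J\in\cJ(v)$, $J'\in\cJ(v')$, and $E$ is a
dyadic interval of document numbers. We first show how to find the best document
of a cell. Call $C_J$ {\em large} if it has more than $s$ elements. There are
$O(n\log^2n/s)$ large sets.

Suppose that $C_J$ or $C_{J'}$ is large. Map each document $d$ of the cell to the
point in $\mathbb{R}^3$ formed by its weight in $C_J$, its weight in $C_{J'}$, and
$o(d)$. These points do not depend on $v$ or $v'$. The best document is an
extreme point in direction $(\mu(v),\mu(v'),1)$. A set of points in
$\mathbb{R}^3$ can be stored in linear space so that an extreme point in a given
direction is found in logarithmic time~\cite{EM85}. We store this structure for
every nonempty cell of this kind. A document lies in $O(\log n)$ intervals $E$,
so the total space is
\[
O\Big(\frac{n\log^2n}{s}\cdot\sum_{J'}|C_{J'}|\cdot\log n\Big)=O(n^2\log^5n/s).
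\]

Suppose instead that neither set is large. For every locus $v$, every
$J\in\cJ(v)$ with $|C_J|\le s$, and every $E$ that meets $C_J$, we create two
copies of $C_J\cap E$. The first has weights $\mu(v)w(v,d)+o(d)$ and the second
has weights $\mu(v)w(v,d)$. The copies have total size $O(ns\log^2n)$, and we
store them with Lemma~\ref{lem:best}. The best document of the cell is a best
common element of the first copy for $(v,J,E)$ and the second copy for
$(v',J',E)$. If either copy does not exist, the cell is empty.

\paragraph{Answering queries.}
We maintain a partition of the unreported answers into cells. The nonempty cells
are kept in a binary heap, keyed by their best value of~(\ref{eq:score}).
Initially there is one cell for each of the $O(\log^2n)$ pairs $(J,J')$, with $E$
covering all the documents. Lemma~\ref{lem:canon} shows that this is a partition.
To report an answer, we extract the top cell $C_J\cap C_{J'}\cap E$ and output
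its best document $d$. We then cut $E\setminus\{d\}$ into $O(\log n)$ dyadic
intervals and insert the corresponding cells. Each cell costs $O(T\log^2n)$ time,
so the first $k$ answers take $O(T\log^4n+kT\log^3n)$ time. The procedure does
not need to know $k$.

\paragraph{More patterns and disjunctive queries.}
For $r>2$ we build the structure above once for each of the $O(n^{r-2})$ tuples
of loci $(v_3,\ldots,v_r)$. We let $\cD'$ be the documents that contain all of
them, and set $o(d)=\sum_{j\ge3}\mu(v_j)w(v_j,d)$. This answers conjunctive
queries within the bounds of Theorem~\ref{thm:topk}. We also keep the structures
for fewer than $r$ patterns. A single pattern is handled by giving it twice and
halving the scores.

For a disjunctive query we run a conjunctive query on every nonempty subset of
the patterns that occur in $\cD$, and merge the resulting streams by decreasing
score. Weights and multipliers are nonnegative. The largest score that a document
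gets in any stream is therefore its true score, which it gets in the stream of
all the patterns it contains. We report each document on its first appearance,
and keep the reported ones in a balanced tree. A document appears fewer than
$2^r$ times, so $k$ answers consume $O(k)$ items of the streams. This proves
Theorem~\ref{thm:topk}, given Lemma~\ref{lem:best}.

\paragraph{Algebraic interpretation.}
The size of an intersection is the inner product of two indicator vectors. All
our results on sets follow from the next theorem, which we prove in
Sections~\ref{sec:halve} and~\ref{sec:ip}. We write $\ip{x}{y}=\sum_ix_iy_i$.

\begin{theorem}\label{thm:ip}
Let $\tau\ge10$, $h\ge1$ and $\Delta\ge2$ be integers, let
$R=\lceil\log\Delta\rceil$, and assume that $300R\tau\log\tau\le\log m$. Let $\FF$
be a prime field of size $m^{O(1)}$ such that $3\tau$ divides $|\FF|-1$. Then
vectors $x_a,y_b\in\FF^\Delta$, for $a,b\in[m]$, can be stored in
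$O(\Delta m^2/2^{h\tau}+\Delta^2m^{3/2})$ words, so that any $\ip{x_a}{y_b}$ is
computed in time
\[
O\bigg(\sum_{j=1}^{h}\binom{R+1}{j}(3\tau)^{2j}\bigg).
\]
\end{theorem}

For $h=1$, a query time of $O(R\tau^2)$ buys a saving of about $2^\tau/\Delta$.

\section{Halving the Dimension}
\label{sec:halve}

This section deals with two groups of $g$ vectors and their $g^2$ inner products.
We express each of them through $O(\tau^2)$ {\em shared} inner products and one
{\em private} inner product, all of at most half the dimension. There are only
$g^2/2^\tau$ shared products in total. From now on $q=3\tau$.

\begin{lemma}\label{lem:halve}
Let $\tau\ge10$, and let $\FF$ be a prime field such that $q$ divides $|\FF|-1$.
There are an integer $g$ with $q^2\le g\le2^{150\tau\log\tau}$, a set $Z$ with
$|Z|\le g^2/2^\tau$, and subsets $Z_{a,b}\subseteq Z$ of size $q^2$, for
$a,b\in[g]$, with the following property. For every $\Delta\ge4\tau^2$ there are
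linear maps $F_z,H_z$ (for $z\in Z$) and $F_{a,b},H_{a,b}$ (for $a,b\in[g]$),
from $(\FF^\Delta)^g$ to vectors of dimension at most $\Delta/2$, such that
\begin{equation}\label{eq:main}
\ip{x_a}{y_b}\;=\;q^{-2}\sum_{z\in Z_{a,b}}\ip{F_z(X)}{H_z(Y)}\;-\;
\ip{F_{a,b}(X)}{H_{a,b}(Y)}
\end{equation}
for all $X=(x_0,\ldots,x_{g-1})$, all $Y=(y_0,\ldots,y_{g-1})$, and all
$a,b\in[g]$.
\end{lemma}

We cut the $g\times g$ table into $4^\tau$ blocks and superimpose all of them on
one domain. Each block is given a direction, and each of its entries is given a
two-dimensional grid in that direction. On such a grid the block itself occupies
the high frequencies. The other blocks, however many, contribute to the sum only
through $\tau^2$ low frequencies, and those form the private product.

\subsection{Choosing the Directions}

The directions come from a standard design~\cite{NW94}. We include the proof to
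fix the constants.

\begin{lemma}\label{lem:design}
Let $\nu=32(q-1)$. There are $4^\tau$ subsets of $[\nu]$, each of size $q-1$,
such that any two of them share fewer than $\tau$ elements.
\end{lemma}
\begin{proof}
Identify $[\nu]$ with $[q-1]\times[32]$, and a string in $[32]^{q-1}$ with the
set of its (position, symbol) pairs. A given string agrees in at least $\tau$
positions with at most
\[
\binom{q-1}{\tau}32^{q-1-\tau}\;\le\;8^\tau\,32^{q-1-\tau}\;=\;32^{q-1}/4^\tau
\]
strings, itself included. Repeatedly picking a string and discarding those
strings therefore yields at least $4^\tau$ sets.
\end{proof}

Index these sets by {\em types} $l=(l_1,l_2)\in[2^\tau]^2$. For $i\in[q]$, let
$v_{l,i}\in\{0,1\}^\nu$ be the indicator vector of the $i$ smallest elements of
set $l$. Let $u_l=v_{l,q-1}$ be the indicator vector of the whole set. For all
$i\in[q]$ we have
\begin{equation}\label{eq:freq}
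u_l\cdot v_{l,i}=i,\qquad\text{and}\qquad
0\le u_l\cdot v_{l',i}<\tau\quad\text{if } l'\ne l.
\end{equation}

Let $G=\ZZ_q^\nu$. A {\em line of type $l$} is a set
$\{\alpha+tu_l: t\in\ZZ_q\}\subseteq G$. It has $q$ points, because $u_l$ has a
coordinate equal to 1. The lines of type $l$ partition $G$, and we number them
arbitrarily with $[q^{\nu-1}]$.

Set $g=2^\tau q^{\nu-1}$ and identify $[g]$ with $[2^\tau]\times[q^{\nu-1}]$. If
$\alpha\in G$ lies on line number $e$ of type $l=(l_1,l_2)$, we define
\[
\row_l(\alpha)=(l_1,e)\in[g],\qquad \col_l(\alpha)=(l_2,e)\in[g].
\]
Both functions are constant on every line of type $l$. Finally, let
$Z=G\times G$.

These choices have the sizes claimed in Lemma~\ref{lem:halve}. For $\tau\ge10$ we
have $q^2\le2^\tau$ and $\log q\le1.5\log\tau$, and also $\nu<96\tau$. Hence
$g\ge q^2$, $\log g\le\tau+144\tau\log\tau\le150\tau\log\tau$, and
$|Z|=q^{2\nu}=g^2q^2/4^\tau\le g^2/2^\tau$.

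\subsection{The Identity}

Let $I=\{\tau,\ldots,q-1\}$, so that $|I|=2\tau$, and let
$\Delta'=\lceil\Delta/(4\tau^2)\rceil$. Pad each $x_a$ with zeros to length
$4\tau^2\Delta'$, and cut it into pieces $x_a^{i,j}\in\FF^{\Delta'}$ indexed by
$i,j\in I$. Cut each $y_b$ in the same way, so that
\[
\ip{x_a}{y_b}=\sum_{i,j\in I}\ip{x_a^{i,j}}{y_b^{i,j}}.
\]
Since $q$ divides $|\FF|-1$, the integer $q$ is invertible in $\FF$, and $\FF$ has
an element $\omega$ of multiplicative order $q$. For $(\alpha,\beta)\in Z$ we
define
\begin{align*}
F_{(\alpha,\beta)}(X)&=\sum_{l}\sum_{i,j\in I}
\omega^{\,v_{l,i}\cdot\alpha+v_{l,j}\cdot\beta}\;x^{i,j}_{\row_l(\alpha)},\\
H_{(\alpha,\beta)}(Y)&=\sum_{l}\sum_{i,j\in I}
\omega^{-v_{l,i}\cdot\alpha-v_{l,j}\cdot\beta}\;y^{i,j}_{\col_l(\beta)}.
\end{align*}
These are vectors of dimension $\Delta'$.

Now fix $a,b\in[g]$. Let $l=(l_1,l_2)$, where $l_1$ is the first component of $a$
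and $l_2$ is the first component of $b$. Fix points $\alpha,\beta\in G$ with
$\row_l(\alpha)=a$ and $\col_l(\beta)=b$. The grid of this pair is
\[
Z_{a,b}=\{z(t,t'):t,t'\in\ZZ_q\},\qquad\text{where}\quad
z(t,t')=(\alpha+tu_l,\ \beta+t'u_l).
\]
Restrict the two maps to the grid and take their discrete Fourier expansions,
with opposite signs:
\[
F_{z(t,t')}(X)=\sum_{\xi,\zeta\in[q]}\phi(\xi,\zeta)\,\omega^{\xi t+\zeta t'},
\qquad
H_{z(t,t')}(Y)=\sum_{\xi,\zeta\in[q]}\psi(\xi,\zeta)\,\omega^{-\xi t-\zeta t'}.
\]
The coefficients $\phi(\xi,\zeta)\in\FF^{\Delta'}$ are linear in $X$, and the
coefficients $\psi(\xi,\zeta)\in\FF^{\Delta'}$ are linear in $Y$. The sum
$\sum_{t\in\ZZ_q}\omega^{et}$ is $q$ if $q$ divides $e$, and zero otherwise.
Therefore
\begin{equation}\label{eq:parseval}
q^{-2}\sum_{z\in Z_{a,b}}\ip{F_z(X)}{H_z(Y)}=
\sum_{\xi,\zeta\in[q]}\ip{\phi(\xi,\zeta)}{\psi(\xi,\zeta)}.
\end{equation}

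We determine where each term in the definitions of $F$ and $H$ contributes.

Consider first the terms of type $l$. On the whole grid, $\row_l$ equals $a$ and
$\col_l$ equals $b$. Let
$\theta_{i,j}=\omega^{v_{l,i}\cdot\alpha+v_{l,j}\cdot\beta}$. By~(\ref{eq:freq}),
the term $(l,i,j)$ of $F$ is $\theta_{i,j}\,x_a^{i,j}\,\omega^{it+jt'}$, and that
of $H$ is $\theta_{i,j}^{-1}\,y_b^{i,j}\,\omega^{-it-jt'}$. These terms contribute
only to the frequency $(i,j)\in I\times I$.

Consider next a type $l'\ne l$. The term $(l',i,j)$ of $F$ may depend on $t$ in a
complicated way, through $\row_{l'}(\alpha+tu_l)$. However, it depends on $t'$
only through the factor $\omega^{(u_l\cdot v_{l',j})t'}$. By~(\ref{eq:freq}), it
contributes only to coefficients $\phi(\xi,\zeta)$ with $\zeta<\tau$.
Symmetrically, the term $(l',i,j)$ of $H$ depends on $t$ only through
$\omega^{-(u_l\cdot v_{l',i})t}$, so it contributes only to coefficients
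$\psi(\xi,\zeta)$ with $\xi<\tau$.

The right side of~(\ref{eq:parseval}) thus splits into four parts.
\begin{itemize}
\item If $\xi\in I$ and $\zeta\in I$, then
$\phi(\xi,\zeta)=\theta_{\xi,\zeta}\,x_a^{\xi,\zeta}$ and
$\psi(\xi,\zeta)=\theta_{\xi,\zeta}^{-1}\,y_b^{\xi,\zeta}$. These summands add up
to $\ip{x_a}{y_b}$.
\item If $\xi<\tau$ and $\zeta\in I$, no term contributes to $\phi(\xi,\zeta)$, so
the summand is zero.
\item If $\xi\in I$ and $\zeta<\tau$, no term contributes to $\psi(\xi,\zeta)$, so
the summand is zero.
\item The $\tau^2$ summands with $\xi<\tau$ and $\zeta<\tau$ remain.
\end{itemize}
Let $F_{a,b}(X)$ be the concatenation of the vectors $\phi(\xi,\zeta)$ with
$\xi,\zeta<\tau$, and let $H_{a,b}(Y)$ be the concatenation of the corresponding
vectors $\psi(\xi,\zeta)$. The fourth part is then
$\ip{F_{a,b}(X)}{H_{a,b}(Y)}$, and~(\ref{eq:main}) follows. All the maps have
dimension at most $\tau^2\Delta'\le\Delta/4+\tau^2\le\Delta/2$. This proves
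Lemma~\ref{lem:halve}.

\section{A Data Structure for Inner Products}
\label{sec:ip}

We now prove Theorem~\ref{thm:ip} by applying the identity recursively. Every
step halves the dimension. A step through a shared product also divides the total
size of the tables by $2^\tau$. We stop when the tables have become small enough
to store, or when the vectors have become short enough to multiply.

\subsection{Structure}

Let $g$, $Z$ and $Z_{a,b}$ be as in Lemma~\ref{lem:halve}. The hypothesis of the
theorem gives $g^R\le\sqrt m$. We add zero vectors until the number of vectors on
each side is a multiple of $g^R$, which at most doubles $m$.

An {\em instance} consists of $m'$ {\em rows} and $m'$ {\em columns}, all vectors
of the same dimension. To {\em expand} it, we cut its rows into consecutive
groups $X_A$ of $g$ vectors, for $A\in[m'/g]$, and cut its columns likewise into
groups $Y_B$. We then create the following instances, each with $m'/g$ rows and
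$m'/g$ columns.
\begin{itemize}
\item For each $z\in Z$, a {\em shared child} with rows $F_z(X_A)$ and columns
$H_z(Y_B)$.
\item For each $(a,b)\in[g]^2$, a {\em private child} with rows $F_{a,b}(X_A)$ and
columns $H_{a,b}(Y_B)$.
\end{itemize}

We build a tree of instances whose root is the input. The {\em label} of a node
is the string over $\{\mathsf S,\mathsf P\}$ that records which steps from the
root were shared and which were private. There are three kinds of nodes.
\begin{enumerate}
\item If the label has $h$ letters $\mathsf S$, the node is a {\em table leaf}. It
stores all the inner products between its rows and its columns.
\item Otherwise, if the dimension is below $4\tau^2$, the node is a {\em vector
leaf}. It stores its rows and columns.
\item Otherwise the node is expanded. It stores only arrays of pointers to its
children.
\end{enumerate}
The dimension at depth $e$ is at most $\Delta/2^e$, so the tree has height at
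most $R$. In particular, $g$ divides the number of rows of every expanded node.
We also store the constant $q^{-2}$, and one global table that lists the sets
$Z_{a,b}$. This table takes $g^2q^2\le g^3=O(m^{3/2})$ words.

To bound the space, fix a label of length $e$ with $j$ letters $\mathsf S$. At
most $g^{2e}/2^{j\tau}$ nodes have this label, and each of them has $m/g^e$ rows
and as many columns. If they are table leaves, then $j=h$, and together they take
at most
\[
\frac{g^{2e}}{2^{h\tau}}\cdot\Big(\frac{m}{g^e}\Big)^2=\frac{m^2}{2^{h\tau}}
\]
words. If they are vector leaves, they take at most
$g^{2e}\cdot2\Delta m/g^e=O(\Delta m^{3/2})$ words. The pointers to them take
$g^{2e}=O(m)$ words. There are fewer than $2^{R+1}\le4\Delta$ labels, so the total
space is $O(\Delta m^2/2^{h\tau}+\Delta^2m^{3/2})$.

\subsection{Queries}

A query gives a row number and a column number at a node. A table leaf answers it
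in constant time, and a vector leaf in $O(\tau^2)$ time. At an expanded node we
write the two numbers as $Ag+a$ and $Bg+b$, with $a,b\in[g]$. We pose the query
$(A,B)$ to the $q^2$ shared children in $Z_{a,b}$ and to the private child
$(a,b)$. We then combine their answers by~(\ref{eq:main}).

Charge every visit to a table leaf to its parent. Each of the other visited nodes
then costs $O(q^2)$ time, and its label has $j<h$ letters $\mathsf S$. The query
visits at most $q^{2j}$ nodes with a given such label, because private steps do
not branch. The number of labels of length at most $R$ with exactly $j$ letters
$\mathsf S$ is $\sum_{e\le R}\binom ej=\binom{R+1}{j+1}$. Hence the query time is
\[
O\bigg(\sum_{j=0}^{h-1}\binom{R+1}{j+1}q^{2j+2}\bigg),
\]
which completes the proof of Theorem~\ref{thm:ip}.

\section{Set Intersection}
\label{sec:sets}

To choose the fields we use Linnik's theorem~\cite{Lin44}: for every integer
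$M\ge2$ there is a prime $\pi\equiv1\pmod M$ with $\pi\le M^{O(1)}$. Note that
$\pi>M$.

\subsection{Small Universes}

We first prove Theorem~\ref{thm:universe}. Let $R=\lceil\log\Delta\rceil$, $h=1$
and $\tau=\lfloor\log m/(300R\log\log m)\rfloor$. Then
$300R\tau\log\tau\le\log m$. If $c'$ is small enough, we also have
$\tau\ge\max\{10,2R\}$. Apply Theorem~\ref{thm:ip} to the indicator vectors of
the sets, over a prime field of size $\pi\equiv1\pmod{3\tau\Delta}$. Since
$\pi>\Delta$, the inner products in this field are the intersection sizes. The
time is $O(R\tau^2)=O(\log^2m)$. As $\Delta\le2^{\tau/2}$ and
$2^{\tau}\le m^{1/300}$, the space is $O(m^2/2^{\tau/2})$. This is the claimed
bound.

\subsection{Arbitrary Sets}

We tabulate the pairs that involve a large set, as in the classical
solution~\cite{CP10}. The small sets are hashed into a small universe, and the
few pairs that the hash function spoils are tabulated as well.

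\begin{lemma}\label{lem:sets}
Let $\tau\ge10$ and $h\ge1$ be integers with $180h\tau^2\log\tau\le\log N$.
Nonempty sets of total size $N$ can be stored in $O(N^2/2^{h\tau/5})$ words, so
that intersection sizes are computed in $O((25\tau^3)^h)$ time.
\end{lemma}
\begin{proof}
Let $s=2^{\lfloor h\tau/5\rfloor}$ and $\Delta=s^3$. Call a set {\em small} if it
has at most $s$ elements. There are at most $N$ sets, and at most $N/s$ of them
are not small.

Choose a function $f$ from the universe to $[\Delta]$ uniformly at random. Call a
pair $(A,B)$ of small sets {\em spoiled} if $f(e)=f(e')$ for some $e\in A$ and
$e'\in B$ with $e\ne e'$. This has probability at most $s^2/\Delta=1/s$. We can
therefore fix an $f$ that spoils at most $N^2/s$ pairs. A dictionary of
$O(N^2/s)$ words stores the answers for the spoiled pairs, and for all the pairs
that include a set that is not small.

For a small set $A$, let the $i$th coordinate of $x_A$ be the number of elements
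of $A$ that $f$ maps to $i$. Over the integers, $\ip{x_A}{x_B}$ counts the pairs
$(e,e')\in A\times B$ with $f(e)=f(e')$. If $(A,B)$ is not spoiled, this number is
$|A\cap B|\le s$. We can then compute it in a prime field of size
$\pi\equiv1\pmod{3\tau s}$. We store the vectors with Theorem~\ref{thm:ip},
adding zero vectors so that $m=N$. The theorem applies because
$R=\log\Delta\le3h\tau/5$. A query searches the dictionary, and computes the
inner product if the pair is not there.

We have $2^{h\tau}\ge s^5$, and the hypothesis implies $s^{14}\le N$. The vectors
thus take $O(s^3N^2/s^5+s^6N^{3/2})=O(N^2/s)$ words. Finally, $R+1\le h\tau$, so
the query time is of the order of
\[
\sum_{j=1}^h\binom{h\tau}{j}(3\tau)^{2j}\;\le\;(\mathrm{e}\tau)^h(9\tau^2)^h
\;\le\;(25\tau^3)^h.
\]
\end{proof}

To prove Theorem~\ref{thm:sets} it remains to choose the parameters. Let
$\rho=\log N/\log T$. If $T<25000$, then $\kappa(N,T)=O(1)$ and the full table
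suffices. If $\rho<6000$, we lower $T$ to $N^{1/6000}$; in this range
$\kappa(N,T)=\Theta(\log N)$, so it changes only by a constant factor. Hence we
may assume that $T\ge25000$ and $\rho\ge6000$. Set
\[
\tau=\Big\lfloor\min\big\{(T/25)^{1/3},\ \sqrt{\rho/60}\,\big\}\Big\rfloor,
\qquad
h=\Big\lfloor\frac{\log T}{\log(25\tau^3)}\Big\rfloor.
\]
Then $\tau\ge10$, $h\ge1$ and $(25\tau^3)^h\le T$. Moreover,
$h\log\tau\le(\log T)/3$, and so
\[
180h\tau^2\log\tau\;\le\;60\tau^2\log T\;\le\;\rho\log T\;=\;\log N.
\]
Thus Lemma~\ref{lem:sets} applies, with query time $O(T)$. If the first term
attains the minimum in $\tau$, then $h\tau=\Omega(T^{1/3})$. Otherwise
$\tau=\Theta(\sqrt\rho)$ and $h=\Omega(\log T/\log(2+\rho))$, which gives
$h\tau=\Omega(\lambda(N,T))$. In both cases $h\tau=\Omega(\kappa(N,T))$, and
Theorem~\ref{thm:sets} follows.

\subsection{The Final Result}

We now add weights and prove Lemma~\ref{lem:best}. First observe that there is a
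constant $c_2>0$ such that
\begin{equation}\label{eq:kappa}
\kappa(N,T)\ge c_2\,\lambda(n,T)\qquad\text{whenever } n\le N\le n^2
\text{ and }\log^2n\le T\le n.
\end{equation}
Indeed, $\lambda(N,T)=\Theta(\lambda(n,T))$ in this range, and
$\lambda(n,T)\le T^{1/4}\sqrt{\log T}=O(T^{1/3})$. We take
$c_1=\min\{1/4,\,cc_2/5\}$, where $c$ is the constant of Theorem~\ref{thm:sets}.

The idea is to reveal the weights one bit at a time, while keeping an element
that is best for the bits seen so far. To improve on that element we move the two
sets to opposite sides of an equation, as in Fredman's trick~\cite{Fre76}. The
equation then becomes an intersection query.

\paragraph{Structure.}
Let all the weights be below $2^L$, where $L=O(\log n)$. If $e\in A$ has weight
$x$ in $A$, write $A_b(e)=\lfloor x/2^b\rfloor$. For every set $A$, every
$e_0\in A$, every $b\in[L]$ and $\delta\in\{1,2\}$, define the unweighted sets
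\begin{align*}
A^+[e_0,b,\delta]&=\{\,(e,\ A_b(e)-A_b(e_0)-\delta):e\in A\,\},\\
A^-[e_0,b]&=\{\,(e,\ A_b(e_0)-A_b(e)):e\in A\,\}.
\end{align*}
For $e_0\in A\cap B$, the intersection $A^+[e_0,b,\delta]\cap B^-[e_0,b]$ has one
pair for each $e\in A\cap B$ such that
\begin{equation}\label{eq:improve}
A_b(e)+B_b(e)=A_b(e_0)+B_b(e_0)+\delta,
\end{equation}
and it has no other pairs.

Take the original sets and all these derived sets. Build a balanced binary tree
over the elements of each one, and form a family with the sets of leaves below
all the tree nodes. The family has total size
\[
N=O(ns\log^2n\cdot sL\cdot\log n)=O(ns^2\log^4n).
\]
This is at most $n^2$, since $s\le\lceil n^{1/4}\rceil$. We add dummy sets if
needed so that $N\ge n$, and store the family with Theorem~\ref{thm:sets}.
By~(\ref{eq:kappa}) and the choice of $c_1$, the space is
$O(N^2/s^5)=O(n^2\log^8n/s)$. The trees, the weights and the dictionaries that
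locate the sets add $O(N)$ words, which is within this bound.

\paragraph{Queries.}
If two of the original or derived sets intersect, we can find a common element in
$O(T\log n)$ time. We descend the tree of the first set, always moving to a child
that meets the second set.

Given $A$ and $B$, we test whether they intersect and, if so, find any
$e_0\in A\cap B$. It maximizes $A_L+B_L$, which is identically zero. Assume
inductively that $e_0$ maximizes $A_{b+1}+B_{b+1}$ over $A\cap B$. Then every
$e\in A\cap B$ satisfies
\begin{align*}
A_b(e)+B_b(e)&\le2\big(A_{b+1}(e)+B_{b+1}(e)\big)+2\\
&\le2\big(A_{b+1}(e_0)+B_{b+1}(e_0)\big)+2\;\le\;A_b(e_0)+B_b(e_0)+2.
\end{align*}
So we look for a solution $e$ of~(\ref{eq:improve}) with $\delta=2$ and, failing
that, with $\delta=1$. If we find one, it replaces $e_0$. In every case $e_0$ now
maximizes $A_b+B_b$. After $L$ rounds it is a best common element, and the total
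time is $O(T\log^2n)$. This proves Lemma~\ref{lem:best}, and with it
Theorem~\ref{thm:topk}.

\paragraph{Counting.}
By Lemma~\ref{lem:canon}, the number of documents that contain two loci $v$ and
$v'$ is the sum of $|C_J\cap C_{J'}|$ over $J\in\cJ(v)$ and $J'\in\cJ(v')$. Let
$\log^2n\le T\le n$, and store the nonempty sets $C_J$ with
Theorem~\ref{thm:sets}. Using~(\ref{eq:kappa}), we count the documents that
contain two patterns in $O(p/\log_\sigma n+T\log^2n)$ time and
$n^2/2^{\Omega(\lambda(n,T))}$ space. Hence the semigroup lower bound
of~\cite{AN16} does not extend to counting in the RAM model.

\section{Conclusions}
\label{sec:concl}

Exact bag-of-words queries on strings can be answered in polylogarithmic time per
document, with less space than a table of answers by a factor
$2^{\Omega(\sqrt{\log n/\log\log n})}$. The same holds for set intersection. The
saving comes from a single identity, in which polynomially many accesses buy an
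exponential reduction in space. We close with four questions.

\paragraph{Truly subquadratic space.}
Is polylogarithmic time possible in $N^{2-\eps}$ space? Our construction stops
short of this for a simple reason. To save a factor $2^\tau$ we must handle sets
of size $2^{\Theta(\tau)}$, so the dimension is halved $\Theta(\tau)$ times. Each
halving divides the number of vectors by $2^{\Theta(\tau\log\tau)}$, and so we
need $\tau^2\log\tau=O(\log N)$. This limits our analysis, but it is not a lower
bound.

\paragraph{Polylogarithmic universes.}
In Theorem~\ref{thm:universe} the exponent misses a constant improvement only by
a factor $(\log\log m)^2$. A version of Lemma~\ref{lem:halve} with
$g=2^{O(\tau)}$ that divides the dimension by $\tau^{\Omega(1)}$ would remove
this factor. It would give truly subquadratic space, with a fixed polylogarithmic
query time, for every polylogarithmic universe.

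\paragraph{Many patterns.}
We use the identity on two of the patterns and tabulate the rest. Can a
multilinear identity make the exponent of the space grow more slowly than $r$?

\paragraph{Practical results.}
The groups in Lemma~\ref{lem:halve} are enormous even for $\tau=10$. It is open
whether some identity of this kind is small enough to help on real collections.

\end{document}
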